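\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\sY}{\mathsf{Y}}
\newcommand{\jb}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sgn}{sgn}

\title{Resolvent estimates outside two convex obstacles\\ with finite regularity boundary}
\author{Claude}
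\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We bound the cutoff Dirichlet resolvent at high frequency $k$ outside two disjoint convex obstacles, with no assumption on their curvature. For smooth obstacles in any dimension its norm is $O(k^\e)$ for every $\e>0$, and it need not stay bounded. For planar obstacles of class $C^s$, $s\ge4$, with parallel flat sides the norm is $O(k^{2/(s+2)})$, and this is optimal. For a single trapped ray at which the gap opens to order $m\ge 4$ the optimal bound is $k^{-4/(m+2)}$. The proof is a positive commutator argument in which the regularity of the boundary enters through a double commutator.
\end{abstract}

\section{Introduction}
Let $K_-,K_+\subset\R^d$, $d\ge2$, be disjoint compact convex sets with nonempty interior, let $\Omega$ be the complement of their union, and let $u$ solve
\begin{equation}\label{helm}
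\begin{cases}
-\Delta u-k^2u=f&\text{in }\Omega,\\
u=0&\text{on }\p\Omega,\\
\p_{|X|}u-iku=o(|X|^{(1-d)/2})&\text{as }|X|\to\infty.
\end{cases}
\end{equation}
Fix an open ball $B_R$ containing both obstacles and put $\Omega_R=\Omega\cap B_R$. We study the norm of the cutoff resolvent,
$$
\rho(k)=\sup\big\{\|u\|_{L^2(\Omega_R)}:\ f=0\text{ outside }\Omega_R,\ \|f\|_{L^2}\le1\big\}.
$$
Without trapped rays this norm is of size $k^{-1}$. Two obstacles always trap the shortest segment joining them. When the curvatures are positive this costs only a factor $\log k$. When they vanish the trapping is stronger, and the size of $\rho(k)$ depends on how the gap between the obstacles opens.

To describe the gap, write $X=(x,y)\in\R\times\R^{d-1}$. After a rigid motion and a dilation, a shortest segment joins $(0,0)\in K_-$ to $(\pi,0)\in K_+$. Then $K_-\subset\{x\le0\}$ and $K_+\subset\{x\ge\pi\}$. Set
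$$
I_-=\{y:(0,y)\in K_-\},\qquad I_+=\{y:(\pi,y)\in K_+\},\qquad I=I_-\cap I_+.
$$
The trapped segments are $[0,\pi]\times\{y\}$ with $y\in I$. For $y$ near $I$ the facing parts of the boundaries are graphs $x=-a_-(y)$ and $x=\pi+a_+(y)$ of nonnegative convex functions. The \emph{gap function} $a=a_-+a_+$ vanishes exactly on $I$. When $d=2$ and $I$ has positive length we translate so that $I=[-b,b]$. Throughout, $C^s$ means $C^{j,s-j}$ with $j=\lceil s\rceil-1$, so $C^4$ means $C^{3,1}$. All estimates are for large $k$.

For smooth obstacles no geometric hypothesis beyond convexity is needed.

\begin{theorem}\label{smooth}
Suppose $\p K_\pm$ are $C^\infty$. For every $\e>0$ there is $C$ such that $\rho(k)\le Ck^\e$.
\end{theorem}

The factor $k^\e$ cannot be replaced by a constant, or by any fixed power of $\log k$.

\begin{theorem}\label{logthm}
Suppose $d=2$, $\p K_\pm$ are $C^\infty$, and $a(y)=\exp(-(|y|-b)_+^{-\alpha})$ near $I=[-b,b]$, where $\alpha,b>0$. Then $\rho(k)\le C(\log k)^{1+1/\alpha}$, and the reverse inequality holds, with another constant, along a sequence $k_j=j+O(1/j)$.
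\end{theorem}

With finitely many derivatives the bound is a power of $k$.

\begin{theorem}\label{finite}
Suppose $\p K_\pm$ are $C^s$ with $s\ge4$.
\begin{enumerate}
\item In every dimension, $\rho(k)\le Ck^{2/(s+1)}$.
\item If $d=2$ and $I=[-b,b]$ with $b>0$, then $\rho(k)\le Ck^{2/(s+2)}$. If moreover $a(y)=(|y|-b)_+^s$ near $I$, the reverse inequality holds along a sequence $k_j=j+O(1/j)$.
\end{enumerate}
\end{theorem}

When the gap opens to finite order around a single ray, the norm decays.

\begin{theorem}\label{type}
Let $d\ge2$ and $m\ge4$, and suppose $\p K_\pm$ are $C^4$. Suppose $a(y)\ge c|y|^m$ and $|\nabla^2a(y)|\le C|y|^{m-2}$ near $0$. Then $\rho(k)\le Ck^{-4/(m+2)}$, and the reverse inequality holds for integer $k$.
\end{theorem}

The planar statements in Theorems \ref{logthm} and \ref{finite} are special cases of one result. It identifies $\rho(k)$ with the reciprocal of the length $\delta$ over which the gap begins to open at frequency $k$.

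\begin{theorem}\label{main}
Suppose $d=2$, $\p K_\pm$ are $C^4$, and $I=[-b,b]$ with $b>0$. Let $\delta=\delta(k)\ge k^{-1/3}$ tend to $0$, and put $w_0=k^{-2}\delta^{-3}$. Assume that in a fixed neighborhood of $I$
\begin{equation}\label{hyp}
a''\le C_0\delta^{-1}|a'|\quad\text{wherever }|a'|\ge w_0 .
\end{equation}
\begin{enumerate}
\item Then $\rho(k)\le C/\delta$.
\item Let $[y_-,y_+]=\{|a'|\le w_0\}$ and let $D(y)$ be the distance to $\{y_-,y_+\}$. Assume also
\begin{equation}\label{hyp2}
|a'|\le C_0w_0\jb{D/\delta}^{-5}\quad\text{on }[y_-,y_+].
\end{equation}
Then $\rho(k)\ge c/\delta$ whenever $k^2-\pi^2/(y_+-y_-)^2$ is the square of an integer.
\end{enumerate}
\end{theorem}

\noindent\textbf{Remarks}
\begin{itemize}
\item Theorem \ref{smooth} follows from part 1 of Theorem \ref{finite} by taking $s$ large. The set $I$ can be a point, a convex body, or a convex set of any dimension in between.
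\item For smooth planar obstacles, Theorem \ref{type} applies whenever $a$ vanishes at $0$ to a finite order greater than two.
\item The examples in Theorems \ref{logthm} and \ref{finite} are obtained by taking $a_\pm=a/2$ near $I$ and closing up the two curves convexly, symmetrically about $y=0$.
\item The proofs use four derivatives of the boundary, and we make no claim for $s<4$. For $d\ge3$ we do not know whether $2/(s+1)$ can always be lowered to $2/(s+2)$.
\end{itemize}

For arbitrary smooth obstacles Burq \cite{Bur98} proved $\rho(k)\le e^{Ck}$. For two convex obstacles with positive curvature, the work of Ikawa \cite{Ika88} gives a polynomial bound, which Burq \cite{Bur04} improved to $Ck^{-1}\log k$. Ikawa \cite{Ika85} showed that resonances can converge to the real axis when the curvature vanishes at the ends of the trapped ray.

The closest earlier work is that of Chandler-Wilde, Spence, Gibbs and Smyshlyaev \cite{CSGS20}. They prove $\rho(k)\le Ck$ for a class of obstacles in dimensions two and three which includes those with $y\,n_y\ge0$ in the plane, $n$ being the normal. In particular the class allows parallel flat sides. For such sides $\rho(k)\ge c$ along a sequence \cite{CM08}, and \cite{CSGS20} records the expectation that the sharp bound is $\rho(k)\le C$. Theorem \ref{smooth} confirms the expected exponent for all smooth convex pairs. Theorem \ref{logthm} shows that the expected bound itself fails, even for smooth convex obstacles in their class. Two smoothly rounded rectangles are also the model trapping geometry in \cite{AGS25}, where conditions on finite element meshes are given in terms of the resolvent norm.

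More is known for warped products without boundary, where variables separate. Christianson and Wunsch \cite{CW13} found the exponent of Theorem \ref{type} in that setting, and Christianson \cite{Chr13} obtained $k^\e$ bounds for infinitely degenerate trapping under a Gevrey type condition. It is noted in \cite{CSGS20} that Ikawa's estimates for flattened obstacles do not appear to give an analogue of the bound in \cite{CW13}. Theorem \ref{type} is that analogue.

Our approach comes from Kleinhenz's work on damped waves on the torus \cite{Kle19}. There a positive commutator with a dilation is localized at a transverse frequency determined by the regularity of the damping $W$. The resulting double commutator is controlled by writing $W$ as a sum of squares, which also gives $|\nabla W|\le CW^{1/2}$. Here the role of $W$ is played by $y\cdot\nabla a$. The exponent $2/(s+2)$ corresponds to the one found for H\"older damping in \cite{DK20}, with $k^2$ in place of the frequency.

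Pseudodifferential cutoffs do not preserve the boundary condition, so we localize instead with Mourre's differential inequality \cite{Mou81}. We use it in the form suited to commutators which are positive but not uniformly so \cite{BKM96}, and we regularize the data as in \cite{ABG96}. The comparison with an absorbing model problem is in the spirit of \cite{DV12}.

\subsection{Outline of Proof}
The notation $\lesssim$ hides constants independent of $k$, of the functions being estimated, and of the parameter $\e$ introduced below. We write $\approx$ when both inequalities hold. Norms without a subscript are $L^2$ norms. For $u,f$ as in \eqref{helm}, with $f=0$ outside $\Omega_R$ and norms taken on $\Omega_R$, put
$$
E^2=k\|f\|\|u\|+\|f\|^2+\|u\|^2.
$$
The first step controls $u$ away from the trapped segments. It is a variant of the multiplier estimate of \cite{CSGS20}, and is proved in Section \ref{s:ext}.

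\begin{lemma}\label{ext}
Suppose $\p K_\pm$ are $C^4$, and let $U$ be a neighborhood of $I$. Then
$$
\|\nabla_yu\|_{L^2(\Omega_R)}+k\|u\|_{L^2(\Omega_R\setminus([0,\pi]\times U))}\lesssim E.
$$
\end{lemma}

It remains to estimate $u$ in a channel around the trapped segments. Let $\cB$ be the commutator of the Helmholtz operator with a vector field that points away from $I$. By convexity $\cB$ is positive, so subtracting $i\e\cB$ from the operator makes it dissipative. Suppose the double commutator is at most $\Lambda$ times $\cB$. Then the resolvent keeps the same size, up to lower order terms, as $\e$ runs from $1/k$ to $1/\Lambda$. At $\e\approx1/\Lambda$ it can be estimated directly from above and below. At $\e=1/k$ it can be compared with the true resolvent, using Lemma \ref{ext}.

Section \ref{s:channel} states these estimates and deduces the upper bounds. The differential inequality in $\e$ is proved in Section \ref{s:absorb}. Sections \ref{s:dilation} and \ref{s:plane} prove the commutator estimates for two choices of vector field, and Section \ref{s:lower} proves the lower bounds. Appendix \ref{app} contains the commutator formulas and two inequalities for nonnegative functions.

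\section{Proof of the exterior estimate Lemma \ref{ext}}\label{s:ext}
For a real Lipschitz vector field $Z$ and a smooth real function $\gamma$ which is constant near $\p B_R$, let
$$
Q=2\Re\sum_{i,j}\p_iZ_j\,\p_iu\,\p_j\bar u+(2\gamma-\dv Z)(|\nabla u|^2-k^2|u|^2)-(\Delta\gamma)|u|^2.
$$
Since $u\in H^2(\Omega_R)$, integration by parts gives Rellich's identity
\begin{equation}\label{rellich}
\int_{\Omega_R}Q+\int_{\p\Omega}(Z\cdot n)|\p_nu|^2=2\Re\int_{\Omega_R} f\,(Z\cdot\nabla\bar u+\gamma\bar u)+T.
\end{equation}
Here $n$ points out of the obstacles, and $T$ is the outward flux through $\p B_R$ of
$$
P=2\Re\big((Z\cdot\nabla\bar u+\gamma\bar u)\nabla u\big)-(|\nabla u|^2-k^2|u|^2)Z.
$$
If $Z=X$ and $\gamma=(d-1)/2$ near $\p B_R$, then
\begin{equation}\label{ML}
T\le2kR\,\Im\int_{\p B_R}\bar u\,\p_{|X|}u=2kR\,\Im\int_{\Omega_R}u\bar f\lesssim E^2.
\end{equation}
This is the inequality of Morawetz and Ludwig \cite{ML68}; see also \cite[Lemma 2.1]{CM08}. It holds in every dimension. Indeed, outside $B_R$ the field $P-2k|X|\Im(\bar u\nabla u)$ has divergence $|\nabla u|^2-|\p_{|X|}u|^2+|\p_{|X|}u-iku|^2\ge0$, and its flux through large spheres tends to zero.

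Choose $R_0<R_1<R$ with $K_\pm\subset B_{R_0}$. We apply \eqref{rellich} three times.

First let $\phi(|X|)$ be smooth and nondecreasing, equal to $0$ on $B_{R_0}$ and to $1$ outside $B_{R_1}$. Take $Z=\phi X$ and $2\gamma=(d-1)\phi+|X|\phi'$. Then $Q\ge\phi(|\nabla u|^2+k^2|u|^2)-C|u|^2$. By \eqref{ML} and Young's inequality,
\begin{equation}\label{annulus}
\int_{B_R\setminus B_{R_1}}|\nabla u|^2+k^2|u|^2\lesssim E^2.
\end{equation}

Next let $\zeta\in C_c^\infty(B_R)$ equal $1$ on $B_{R_1}$, and let $\Pi X$ be the point of $[0,\pi]\times\{0\}$ nearest to $X$. Take $Z=\zeta\,(X-\Pi X)$ and $\gamma=\zeta(d-1)/2$. On $\p K_\pm$ we have $\Pi X\in K_\pm$, so $Z\cdot n\ge0$ by convexity. In $B_{R_1}$,
$$
Q=2|\nabla_yu|^2\quad\text{if }0<x<\pi,\qquad Q=|\nabla u|^2+k^2|u|^2\quad\text{if }x\notin[0,\pi],
$$
and $|Z\cdot\nabla u|^2\lesssim Q$. The annulus is controlled by \eqref{annulus}. Hence
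\begin{equation}\label{behind}
\int_{\Omega_R}|\nabla_yu|^2+\int_{\Omega_R\cap\{x\notin[0,\pi]\}}|\nabla u|^2+k^2|u|^2\lesssim E^2.
\end{equation}

Finally let $\xi(y)$ be smooth and real with compact support disjoint from $I_+$. There is $\tau>0$ such that $x>\pi+\tau$ at all points of $K_+$ with $y\in\operatorname{supp}\xi$. Let $p(x)$ be Lipschitz, equal to $x$ on $[0,\pi]$ and zero outside $[0,\pi+\tau]$. Take $Z=(\zeta\xi^2p,0)$, which vanishes on $\p\Omega$, and $\gamma=0$. For $0<x<\pi$ and $X\in B_{R_1}$,
$$
Q\ge\tfrac12\xi^2(|\p_xu|^2+k^2|u|^2)-C|\nabla_yu|^2.
$$
All other regions are controlled by \eqref{annulus} and \eqref{behind}, so $k\|\xi u\|\lesssim E$. By symmetry the same holds when the support of $\xi$ is disjoint from $I_-$. Since $I=I_-\cap I_+$, a partition of unity in $y$ completes the proof. \qed

\section{Proof of the upper bounds}\label{s:channel}
From now on $\nabla$ is the gradient in $y$, and $\p K_\pm$ are at least $C^4$. Fix a convex neighborhood of $I$ on which $a_\pm$ are as regular as the boundary. There define
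$$
\sY=y\cdot\nabla,\qquad W_\pm=\sY a_\pm,\qquad W=W_-+W_+,\qquad W_1=\sY W.
$$
Since $a_\pm$ are convex and vanish at $0$,
\begin{equation}\label{convex}
0\le a_\pm\le W_\pm\le\sY W_\pm.
\end{equation}

\subsection{The Channel}
Small constants $\kappa$ and $\sigma$, independent of $k$, will be chosen in that order. Let $Y=\{a<4\sigma\}$, which shrinks to $I$ as $\sigma\to0$. Let $\cC=(0,\pi)\times Y$ and $\cH=H^1_0(\cC)$. The function $\theta(t)=(e^{t/\kappa}-1)/(e^{\pi/\kappa}-1)$ satisfies $\theta'>0$ and $\theta^2\le\kappa\theta'$ on $[0,\pi]$. The substitution
$$
x=\psi(t,y)=t+\theta(t)a_+(y)-\theta(\pi-t)a_-(y)
$$
identifies $\cC$ with the channel $\{-a_-<x<\pi+a_+,\ y\in Y\}$. Put $J=\psi_t\ge1$, $\beta=\nabla\psi$ and $A=(1+|\beta|^2)/J$. In these coordinates $J(-\Delta-k^2)$ corresponds to the symmetric form
$$
q(v,w)=\int Av_tw_t-\beta\cdot(v_t\nabla w+w_t\nabla v)+J\,\nabla v\cdot\nabla w-k^2Jvw.
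$$
Forms are bilinear, with no complex conjugation, and integrals are over $\cC$ with respect to $dt\,dy$.

Let $\chi=\chi_0(a)^2$, where $0\le\chi_0\le1$ is smooth, vanishes on $[0,2\sigma]$ and equals $1$ on $[3\sigma,\infty)$. Waves leaving the channel will be absorbed by
$$
\cD(v,w)=\int\chi\,(v_tw_t+\nabla v\cdot\nabla w+k^2vw).
$$

\subsection{Commutator Estimates}
Fix $\chi_1\in C_c^\infty(Y)$ with $0\le\chi_1\le1$ and $\chi_1=1$ on $\{a\le3\sigma\}$. For a smooth real vector field $Z(y)$, which may depend on $k$, put
$$
\cX=\chi_1Z\cdot\nabla+\tfrac12\dv(\chi_1Z).
$$
The commutator of a form $\cA$ is $\cA'(v,w)=\cA(\cX v,w)+\cA(v,\cX w)$. It extends to $\cH$ and is computed in Lemma \ref{formula}. We write $\cB=q'$, so that $\cB'$ is the double commutator. Given weights $\nu(y)\ge1$ and $\omega(y)\ge0$, let
$$
N(v)^2=\int\nu|\nabla v|^2+W|v_t|^2+(1+\omega+k^2W)|v|^2.
$$

\begin{definition}\label{adm}
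Let $1\le\Lambda\le k^{1/2}$ and $k^{-1/2}\le r\le1$, and fix $\eta\in(1/2,1]$. Suppose that $\nu\lesssim\Lambda$, and that $\nu$, $\omega$ and the derivatives of $Z$ of order at most three are bounded uniformly in $k$ on $\{a\ge\sigma\}$. Then $Z$ is \emph{admissible with parameters $(\Lambda,r,\eta)$} if for all $v,w\in\cH$
\begin{gather}
\cB(v,\bar v)+C\cD(v,\bar v)\gtrsim N(v)^2,\qquad|\cB(v,w)|\lesssim N(v)N(w),\qquad\|\cX v\|\lesssim N(v),\label{A1}\\
|\cB'(v,v)|\lesssim\Lambda N(v)^2+\int W_1(|v_t|^2+k^2|v|^2),\label{A2}\\
k^2\int W_1|v|^2\lesssim\Lambda N(v)^2,\label{A3}
\end{gather}
and if for each $\e\in(0,1]$ one can write $v=v_1+v_2$, with $v_1\in\cH$, so that
\begin{equation}\label{A4}
\|v\|\lesssim rN(v),\qquad\|\cX v_1\|+\e^{-1}\|v_2\|\lesssim r\e^{\eta-1}N(v).
\end{equation}
\end{definition}

When $r=\eta=1$, condition \eqref{A4} follows from \eqref{A1} by taking $v_2=0$. On $\{a\ge\sigma\}$ we have $W\ge\sigma$, so there the integrand of $N(v)^2$ is comparable to $|v_t|^2+|\nabla v|^2+k^2|v|^2$. The cutoff $\chi_1$ changes $\cB$ and $\cB'$ only where $\chi=1$, and only by terms of that size. It can therefore be ignored when checking \eqref{A1} and \eqref{A2}.

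\begin{lemma}\label{dilation}
For suitable $\kappa,\sigma$, the field $Z=y$ with $\nu=1$ and $\omega=0$ is admissible
\begin{enumerate}
\item with parameters $(k^{2/(s+1)},1,1)$ if $\p K_\pm$ are $C^s$, $s\ge4$;
\item with parameters $(1,k^{-2/(m+2)},m/(m+2))$ under the hypotheses of Theorem \ref{type}.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{plane}
Under the hypotheses of Theorem \ref{main}, part 1, and for suitable $\kappa,\sigma$, there is an admissible field with parameters $(1/\delta,1,1)$.
\end{lemma}

These are proved in Sections \ref{s:dilation} and \ref{s:plane}.

\subsection{Absorption Estimate}
Let $q_\e=q-i\cD-i\e\cB$. The next proposition is proved in Section \ref{s:absorb}.

\begin{proposition}\label{absorb}
Let $Z$ be admissible. There is $c_0>0$ with the following property. For $0<\e\le\e_0:=c_0/\Lambda$ and $g\in L^2(\cC)$, there is a unique $v=G_\e g\in\cH$ with $q_\e(v,w)=\int gw$ for all $w\in\cH$. For real $g$, the number $F_\e(g)=\int g\,G_\e g$ satisfies
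\begin{gather}
\cD(v,\bar v)+\e N(v)^2\lesssim|F_\e(g)|,\label{energy}\\
|F_\e(g)|+r^2\|g\|^2\approx|F_{\e_0}(g)|+r^2\|g\|^2.\label{stable}
\end{gather}
Moreover $\|G_\e\|_{L^2\to L^2}\lesssim\Lambda r^2$.
\end{proposition}

\subsection{Combination of Estimates}
\begin{proposition}\label{combine}
If there is an admissible field then $\rho(k)\lesssim\Lambda r^2$. If also $r=1$, then
\begin{equation}\label{fromabove}
|F_{\e_0}(g)|\lesssim1+\rho(k)
\end{equation}
for all real $g$ supported in $\{a<\sigma\}$ with $\|g\|\lesssim1$.
\end{proposition}

\begin{proof}
Let $u$ solve \eqref{helm}. Let $\varphi(y)$ be a smooth cutoff equal to $1$ on $\{a\le\sigma\}$ and supported in $\{a<2\sigma\}$. Regard the restriction of $\varphi u$ to the channel as an element of $\cH$. Then
$$
q(\varphi u,w)=\int J(\varphi f+f_1)w,\qquad f_1=-[\Delta,\varphi]u.
$$
By Lemma \ref{ext}, $\|f_1\|\lesssim E$. Also $f_1$ is supported in $\{a\ge\sigma\}$, so
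\begin{equation}\label{f1}
\Big|\int Jf_1w\Big|\lesssim k^{-1}EN(w).
\end{equation}
Apply the virial identity \eqref{virial} to $q$ and the pair $\varphi u,\varphi\bar u$. Since $\cD(\varphi u,\cdot)=0$, \eqref{A1} gives
$$
N(\varphi u)^2\lesssim\cB(\varphi u,\varphi\bar u)\lesssim E\|\cX(\varphi u)\|\lesssim EN(\varphi u).
$$
Thus $N(\varphi u)\lesssim E$.

Now let $g$ be real and $v=G_{1/k}g$. Testing the equation for $v$ with $\varphi u$ gives
$$
\int g\varphi u=\int J(\varphi f+f_1)v-ik^{-1}\cB(v,\varphi u).
$$
By \eqref{f1}, \eqref{A1} and \eqref{energy},
\begin{equation}\label{glue}
\Big|\int g\varphi u-\int J\varphi fv\Big|\lesssim k^{-1}EN(v)\lesssim k^{-1/2}E\,|F_{1/k}(g)|^{1/2}.
\end{equation}
Write $L=\Lambda r^2$, so that $k^{-1}\le L\le k^{1/2}$. Take the supremum over real $g$ with $\|g\|\le1$ and use $\|G_{1/k}\|\lesssim L$. This bounds $\|\varphi u\|$ on the channel by $C(L\|f\|+(L/k)^{1/2}E)$. On the rest of $\Omega_R$, Lemma \ref{ext} bounds $u$ by $CE/k\le C(L/k)^{1/2}E$. Hence
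$$
\|u\|^2\lesssim L^2\|f\|^2+L\|f\|\|u\|+(L/k)\|u\|^2.
$$
For large $k$ this gives $\|u\|\lesssim L\|f\|$.

For the second claim choose $f=g/J$ in the channel and $f=0$ elsewhere. Then $\int J\varphi fv=F_{1/k}(g)$, so \eqref{glue} gives $|F_{1/k}(g)|\lesssim\|u\|+E^2/k$. Since $\|u\|\lesssim\rho(k)\lesssim k$, this is $\lesssim1+\rho(k)$. Now use \eqref{stable}.
\end{proof}

With Lemma \ref{dilation}, this proves Theorem \ref{smooth}, part 1 of Theorem \ref{finite} and the upper bound in Theorem \ref{type}. With Lemma \ref{plane}, it proves part 1 of Theorem \ref{main}.

For part 2 of Theorem \ref{finite}, take $\delta=k^{-2/(s+2)}$, so that $\delta\ge k^{-1/3}$ and $w_0=\delta^{s-1}$. The function $|a'|$ is nondecreasing in $|y|$ on each side of $0$. By \eqref{markov}, $a''\lesssim\delta^{-1}(|a'|+w_0)$, which gives \eqref{hyp}.

For Theorem \ref{logthm}, put $z=|y|-b$ and $\delta=(\log k)^{-1-1/\alpha}$. For small $z>0$ we have $a''/|a'|\approx z^{-\alpha-1}$. The point $z_0$ at which $|a'|=w_0$ satisfies $z_0^{-\alpha}\approx\log k$. Therefore
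\begin{equation}\label{logder}
a''\lesssim\delta^{-1}|a'|\quad\text{for }z\ge z_0,\qquad a''\gtrsim\delta^{-1}|a'|\quad\text{for }0<z\le z_0.
\end{equation}
The first inequality is \eqref{hyp}. This completes the proof of the upper bounds, given Proposition \ref{absorb} and Lemmas \ref{dilation} and \ref{plane}.

\section{Proof of the absorption estimate Proposition \ref{absorb}}\label{s:absorb}
If $c_0$ is small, \eqref{A1} gives
$$
-\Im q_\e(v,\bar v)=\cD(v,\bar v)+\e\cB(v,\bar v)\gtrsim\cD(v,\bar v)+\e N(v)^2.
$$
The real part $q(v,\bar v)$ satisfies G\aa rding's inequality. By the Fredholm alternative $G_\e$ exists, and it depends smoothly on $\e>0$. For real $g$ and $v=G_\e g$ we have $-\Im q_\e(v,\bar v)=\Im F_\e(g)$, which proves \eqref{energy}.

\subsection{Estimate of the double commutator}
We claim that $v=G_\e g$ satisfies
\begin{equation}\label{double}
|\cB'(v,v)|\lesssim\Lambda N(v)^2+r\|g\|N(v).
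\end{equation}
By \eqref{A2} and \eqref{A3} it is enough to bound $\int W_1|v_t|^2$ by the right side.

Test the equation with $W_1\bar v$. The function $W_1$ is Lipschitz, and $|\beta|^2\lesssim W$ by \eqref{glaeser} and \eqref{convex}. The principal part of $q$ is $J^{-1}|v_t|^2+J|\nabla v-J^{-1}\beta v_t|^2$. Therefore
$$
\Re q(v,W_1\bar v)\ge\int W_1(J^{-1}|v_t|^2-k^2J|v|^2)-CN(v)^2.
$$
Also $|\cD(v,W_1\bar v)|\lesssim N(v)^2$. Since $\nu\lesssim\Lambda$, we have $N(W_1v)\lesssim\Lambda^{1/2}N(v)$, and so $\e|\cB(v,W_1\bar v)|\lesssim N(v)^2$. Finally $|\int gW_1\bar v|\lesssim r\|g\|N(v)$. Together with \eqref{A3}, these prove \eqref{double}.

The absorbing term is handled in a similar way. Since $|\nabla\chi|\lesssim\chi^{1/2}$, Lemma \ref{formula} gives, for every $v\in\cH$,
\begin{equation}\label{Dprime}
|\cD'(v,v)|\lesssim\int\chi^{1/2}(|v_t|^2+|\nabla v|^2+k^2|v|^2)\lesssim\cD(v,\bar v)^{1/2}N(v).
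\end{equation}

\subsection{The differential inequality}
The operator $\cX$ generates a real unitary group on $L^2(\cC)$, so it is skew adjoint. Fix a real $g$ and put $g_\e=(1-\e^2\cX^2)^{-1}g$, which is also real. By the spectral theorem, each of
$$
\cX g_\e,\qquad\p_\e g_\e,\qquad\e^{-1}(g-g_\e)
$$
has the form $\cX h$ with $\|h\|+\e\|\cX h\|\lesssim\|g\|$. For such $h$ and any $w\in\cH$, the splitting in \eqref{A4} gives
\begin{equation}\label{pair}
\Big|\int(\cX h)w\Big|\le\|h\|\|\cX w_1\|+\|\cX h\|\|w_2\|\lesssim r\e^{\eta-1}\|g\|N(w).
\end{equation}

Let $v=G_\e g_\e$ and $F(\e)=F_\e(g_\e)$. Because $q_\e$ is symmetric,
$$
\frac{dF}{d\e}=2\int(\p_\e g_\e)v+i\cB(v,v).
$$
The virial identity \eqref{virial} for $q_\e$ reads
$$
\cB(v,v)=-2\int(\cX g_\e)v+i\cD'(v,v)+i\e\cB'(v,v).
$$
By \eqref{energy}, $\cD(v,\bar v)\lesssim|F|$ and $N(v)^2\lesssim|F|/\e$. Inserting \eqref{double}, \eqref{Dprime} and \eqref{pair}, we obtain
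$$
\Big|\frac{dF}{d\e}\Big|\lesssim\e^{\eta-3/2}\,r\|g\|\,|F|^{1/2}+(\e^{-1/2}+\Lambda)|F|\lesssim(\e^{\eta-3/2}+\Lambda)(|F|+r^2\|g\|^2).
$$
Since $\eta>1/2$, the integral of $\e^{\eta-3/2}+\Lambda$ over $(0,\e_0)$ is bounded. By Gr\"onwall's inequality, used in both directions, all values of $|F(\e)|+r^2\|g\|^2$ on $(0,\e_0]$ are comparable.

To remove the regularization, use symmetry, \eqref{pair} and \eqref{energy}:
$$
|F_\e(g)-F(\e)|=\Big|\int(g-g_\e)(G_\e g+G_\e g_\e)\Big|\lesssim\e^{\eta-1/2}\,r\|g\|\big(|F_\e(g)|^{1/2}+|F(\e)|^{1/2}\big).
$$
It follows that $|F_\e(g)|+r^2\|g\|^2\approx|F(\e)|+r^2\|g\|^2$. This proves \eqref{stable}.

At $\e=\e_0$, \eqref{A4} and \eqref{energy} give $|F_{\e_0}(g)|\lesssim r\|g\|(\Lambda|F_{\e_0}(g)|)^{1/2}$. So by \eqref{stable}, $|F_\e(g)|\lesssim\Lambda r^2\|g\|^2$ for every $\e\le\e_0$ and every real $g$. The form $\int g_1G_\e g_2$ is symmetric, and polarization gives the bound on $G_\e$. \qed

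\section{Proof of the commutator estimate Lemma \ref{dilation}}\label{s:dilation}
\subsection{The first and second commutators}
The functions $a_\pm$, $W_\pm$ and $\sY W_\pm$ are nonnegative and $C^{1,1}$, so Glaeser's inequality \eqref{glaeser} applies to each of them. Let
$$
V=\sY J=\theta'(t)W_++\theta'(\pi-t)W_-,
$$
so that $V\approx W$ once $\kappa$ is fixed. We have $\beta=\theta(t)\nabla a_+-\theta(\pi-t)\nabla a_-$ and $\sY\nabla=\nabla(\sY-1)$. Using \eqref{convex} and $\theta^2\le\kappa\theta'$, we get
\begin{equation}\label{beta}
|\beta|^2+|\sY\beta|^2\le C_1\kappa V,\qquad|\sY^2\beta|^2\lesssim W_1,
\end{equation}
where $C_1$ does not depend on $\kappa$ or $\sigma$. Choose $\kappa$ with $C_1\kappa\le1/20$. Then choose $\sigma$ so that $J^2\le5/4$ and $V\le1$ on $\cC$.

By Lemma \ref{formula}, and ignoring $\chi_1$,
$$
\cB(v,w)=\int(-\sY A)v_tw_t+(\sY\beta-\beta)\cdot(v_t\nabla w+w_t\nabla v)+(2J-V)\nabla v\cdot\nabla w+k^2Vvw.
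$$
Here $2J-V\ge1$, and by \eqref{beta}
\begin{gather*}
-\sY A=\frac{V(1+|\beta|^2)}{J^2}-\frac{2\beta\cdot\sY\beta}{J}\ge\frac34V,\\
2|\sY\beta-\beta||v_t||\nabla v|\le\tfrac12|\nabla v|^2+\tfrac15V|v_t|^2.
\end{gather*}
Together with Poincar\'e's inequality in $Y$, this proves the first estimate in \eqref{A1}. The other two are immediate from \eqref{beta} and the definition of $N$.

Applying Lemma \ref{formula} again, the four coefficients of $\cB'$, in the same order, are
$$
\sY^2A,\qquad-(\sY-1)^2\beta,\qquad(\sY-2)^2J,\qquad-k^2\sY^2J.
$$
By \eqref{convex} and \eqref{beta} they are $O(W_1)$, $O(W_1^{1/2})$, $O(1)$ and $O(k^2W_1)$. This proves \eqref{A2} for any $\Lambda\ge1$.

\subsection{Finite regularity}
Let $\Lambda=k^{2/(s+1)}$ and $w_*=\Lambda^{1-s}=\Lambda^2/k^2$. The function $\tau\mapsto W(\tau y)$ is nonnegative, nondecreasing and $C^{s-1}$ on $[0,1]$. Applying \eqref{markov} at $\tau=1$ with $\delta=1/\Lambda$ gives $W_1\lesssim\Lambda(W+w_*)$. So the part of the integral in \eqref{A3} over $\{W\ge w_*\}$ is acceptable. For the other part, integrate by parts:
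\begin{align*}
k^2\int_{\{W<w_*\}}W_1|v|^2&=-k^2\int\min(W,w_*)\big((d-1)|v|^2+2\Re(\bar v\,\sY v)\big)\\
&\lesssim k^2w_*^{1/2}\|W^{1/2}v\|\|\nabla v\|\le\Lambda N(v)^2.
\end{align*}
This proves \eqref{A3}, and so part 1.

\subsection{Finite order of vanishing}
Under the hypotheses of Theorem \ref{type}, $W_1\approx W\approx|y|^m$, so \eqref{A3} holds with $\Lambda=1$. Let $r=k^{-2/(m+2)}$, so that $k^2r^m=r^{-2}$. For $r'>0$,
\begin{equation}\label{tail}
\|v\|_{L^2(|y|>r')}\lesssim k^{-1}(r')^{-m/2}N(v).
\end{equation}
Combining this with $\|v\|\lesssim r\|\nabla v\|+\|v\|_{L^2(|y|>r)}$ gives $\|v\|\lesssim rN(v)$.

Now put $r'=r\e^{-2/(m+2)}$ and $v_1=\phi(y/r')v$, where $\phi\in C_c^\infty$ equals $1$ on the unit ball. With $\eta=m/(m+2)$,
$$
\|\cX v_1\|\lesssim r'\|\nabla v\|+\|v\|\lesssim r\e^{\eta-1}N(v),\qquad\|v-v_1\|\lesssim r\e^\eta N(v),
$$
where the second bound is \eqref{tail}. This is \eqref{A4}. \qed

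\section{Proof of the planar commutator estimate Lemma \ref{plane}}\label{s:plane}
The dilation gives the same weight to $|v_y|^2$ throughout the channel. We improve on it with a field whose derivative is of size $\Lambda=1/\delta$ where the gap begins to open.

Take $\kappa=1$. In Sections \ref{s:field} and \ref{s:pos} implicit constants are independent of $\sigma$ and of a large constant $M$ chosen below, and $o(1)$ denotes a quantity that can be made small by taking $\sigma$ small and then $k$ large.

Since $a'$ and $a''$ vanish for $|y|\le b$, we have $W\approx|a'|$ and $W_1\approx|a'|+a''$. By convexity $|a_\pm'|\le|a'|$ and $0\le a_\pm''\le a''$. By \eqref{glaeser}, $|a_\pm'''|^2\lesssim a''$. Integrating $((a'')^2)'=2a''a'''$ from $\pm b$ gives $(a'')^2\le2|a'|\sup_Y|a'''|$, and $a'''$ vanishes on $I$. In summary,
\begin{equation}\label{planar}
|\beta|+|J_y|\lesssim|a'|,\quad|\beta_y|+|J_{yy}|\lesssim a'',\quad|\beta_{yy}|^2\lesssim a'',\quad(a'')^2=o(1)|a'|.
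\end{equation}

\subsection{The vector field}\label{s:field}
Let $\ell=M\delta$. Let $\mu$ be the measure $w_0^{-1}a''\,dy$ restricted to $[y_-,y_+]=\{|a'|\le w_0\}$. It has mass one on each side of $I$. Since $w_0\le1/k$, we have $y_\pm\to\pm b$.

Fix a smooth function $H\approx\jb{\tau}^{-2}$ with $H(\tau)=(1-\tau)^{-2}$ for $\tau\le0$ and $|H^{(j)}|\lesssim\jb{\tau}^{-2-j}$. Write $\tau=\sgn(y')(y-y')/\ell$, and define
$$
\nu(y)=1+\ell^{-1}\int H(\tau)\,d\mu(y'),\qquad\omega(y)=\ell^{-3}\int\jb{\tau}^{-4}d\mu(y'),\qquad Z(y)=\int_0^y\nu.
$$
On $Y$ the function $Z$ has the sign of $y$, and $|y|\le|Z|\lesssim1$. Thus $ZJ_y\approx|a'|$. Directly, or by the Cauchy--Schwarz inequality,
\begin{equation}\label{Zbounds}
\nu\lesssim\Lambda,\quad|Z''|\lesssim\Lambda\nu,\quad|Z''|^2\lesssim\nu\omega,\quad|Z'''|^2\lesssim\Lambda^2\nu\omega,\quad(\nu-1)^2\lesssim\ell\omega.
\end{equation}
The last of these gives $\|\cX v\|\le CN(v)$. The set $\{a\ge\sigma\}$ stays a fixed distance from the support of $\mu$, so the uniform bounds required in Definition \ref{adm} hold there.

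We also need
\begin{equation}\label{nua}
\nu|a'|=o(1).
\end{equation}
Let $z$ be the distance from $y$ to $[y_-,y_+]$. Then $\nu\lesssim1+(z+\ell)^{-1}$ and $|a'|\le w_0+z\sup_Ya''$. Since $w_0/\delta\le k^{-2/3}$, \eqref{nua} follows.

\subsection{Positivity of the commutator}\label{s:pos}
In the notation of Lemma \ref{formula}, the coefficients of $\cB$ are
\begin{gather*}
c_1=-ZA_y,\qquad c_2=Z\beta_y-\nu\beta,\qquad c_3=2\nu J-ZJ_y,\\
c_4=-\tfrac12\beta Z'',\qquad c_5=\tfrac12JZ'',\qquad c_6=k^2ZJ_y.
\end{gather*}
By \eqref{planar}, \eqref{Zbounds}, \eqref{nua} and $\Lambda^2\le k^{2/3}$,
\begin{gather*}
c_1\approx|a'|,\qquad c_2^2=o(1)\nu|a'|,\qquad c_3=(2+o(1))\nu,\\
c_4=o(1)k|a'|,\qquad c_5=\tfrac12(1+o(1))Z'',\qquad c_6\approx k^2|a'|.
\end{gather*}
These give $|\cB(v,w)|\lesssim N(v)N(w)$. Ignoring $\chi_1$, they also give
\begin{equation}\label{Blower}
\cB(v,\bar v)\ge\int\big(2\nu|v_y|^2+Z''\Re(\bar vv_y)\big)+c\int|a'|(|v_t|^2+k^2|v|^2)-o(1)N(v)^2.
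\end{equation}

The first integral is handled by a Hardy inequality: for compactly supported $h\in H^1(\R)$,
\begin{equation}\label{hardy}
\int_\R2H|h'|^2+H'\Re(\bar hh')\,d\tau\ge c\int_\R H|h'|^2+\jb{\tau}^{-4}|h|^2\,d\tau-C\int_0^\infty|h|^2\,d\tau.
\end{equation}
To see this, put $p=1-\tau$. For $\tau<0$ the integrand on the left equals
$$
2p^{-2}|h'|^2+4p^{-3}\Re(\bar hh')+3p^{-4}|h|^2-(p^{-3}|h|^2)'.
$$
The first three terms form a positive definite quadratic form in $p^{-1}h'$ and $p^{-2}h$. The last integrates to $-|h(0)|^2$. For $\tau>0$ the integrand is at least $H|h'|^2-C|h|^2$. Finally $|h(0)|^2\le\frac12\int_0^1H|h'|^2+C\int_0^1|h|^2$, and \eqref{hardy} follows.

Apply \eqref{hardy} to $v(t,\cdot)$, extended by zero, in the variable $\tau$. Then integrate in $t$ and against $d\mu(y')$. For fixed $y$, the set of $y'$ with $\tau>0$ has measure $\min(|a'(y)|,w_0)/w_0$. Also $\ell^{-3}/w_0=M^{-3}k^2$. Hence
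$$
\int2\nu|v_y|^2+Z''\Re(\bar vv_y)\ge c\int(\nu|v_y|^2+\omega|v|^2)-CM^{-3}k^2\int|a'||v|^2.
$$
Fix $M$ so large that the last term is absorbed in \eqref{Blower}, and then fix $\sigma$ small. With Poincar\'e's inequality, this proves \eqref{A1}.

\subsection{Estimate of the double commutator}
Apply Lemma \ref{formula} to the coefficients $c_j$ above, noting that $\p_yc_2=Z\beta_{yy}-Z''\beta$. By \eqref{planar}, \eqref{Zbounds} and \eqref{nua}, the coefficients of $\cB'$ satisfy
\begin{align*}
|c_1'|&\lesssim a''+\Lambda|a'|,&|c_2'|&\lesssim(a'')^{1/2}+\Lambda(\nu|a'|)^{1/2},&|c_3'|&\lesssim\Lambda\nu,\\
|c_4'|&\lesssim\Lambda^2(a''+\Lambda|a'|),&|c_5'|&\lesssim\Lambda(\nu\omega)^{1/2},&|c_6'|&\lesssim k^2(a''+\Lambda|a'|)+\Lambda\omega.
\end{align*}
Since $\Lambda^2\le k$ and $a''\lesssim W_1$, these imply \eqref{A2}.

It remains to prove \eqref{A3}, that is, $k^2\int a''|v|^2\lesssim\Lambda N(v)^2$. Outside $[y_-,y_+]$ this follows from \eqref{hyp}. Inside, $k^2a''\,dy=\delta^{-3}d\mu$. The trace inequality
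$$
\|v(\cdot,y')\|^2\lesssim\int_{|y-y'|<\ell}\ell\|v_y(\cdot,y)\|^2+\ell^{-1}\|v(\cdot,y)\|^2\,dy
$$
and the definitions of $\nu$ and $\omega$ give $\int\|v(\cdot,y')\|^2d\mu(y')\lesssim\ell^2N(v)^2$. Since $\delta^{-3}\ell^2=M^2\Lambda$, the proof is complete. \qed

\section{Proof of the lower bounds}\label{s:lower}
\subsection{Lower bound in Theorem \ref{type}}
Let $k$ be an integer and $r=k^{-2/(m+2)}$. Put $u=\phi(y/r)\sin(kt)$ in the channel and $u=0$ elsewhere, where $\phi\in C_c^\infty$ is not identically zero. Since $0\le\nabla^2a_\pm\le\nabla^2a$, on the support of $u$ we have
$$
A-1,\ A_t,\ J-1=O(r^m),\qquad\beta,\ \beta_t,\ \nabla J=O(r^{m-1}),\qquad\dv\beta=O(r^{m-2}).
$$
From the formula for $q$,
$$
\|(\Delta+k^2)u\|\lesssim(r^{-2}+k^2r^m+kr^{m-2})\|u\|\lesssim r^{-2}\|u\|.
$$
The function $u$ has compact support and vanishes on $\p\Omega$, so it solves \eqref{helm} with $f=-(\Delta+k^2)u$. Hence $\rho(k)\gtrsim r^2$. \qed

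\subsection{Lower bound in Theorem \ref{main}}
Use the field of Section \ref{s:plane}. By \eqref{fromabove}, and because $\delta\to0$, it is enough to find a real $g$ supported in $\{a<\sigma\}$ with $\|g\|\approx1$ and $|F_{\e_0}(g)|\gtrsim1/\delta$.

Let $k^2=j^2+\pi^2/(y_+-y_-)^2$ with $j$ a positive integer. Put
$$
\phi(y)=\sin\frac{\pi(y-y_-)}{y_+-y_-},\qquad g=\phi(y)\sin(jt)\quad\text{for }y\in[y_-,y_+],
$$
and $g=0$ elsewhere. Then $g\in\cH$ and $|\phi|\lesssim D$.

We first record some consequences of \eqref{hyp2} on $[y_-,y_+]$. Integrating it gives $k^2a\lesssim\delta^{-2}\jb{D/\delta}^{-4}$. It also gives $\mu\{D>\tau\delta\}\lesssim\jb{\tau}^{-5}$. So at least half of the mass of $\mu$ on each side lies within $C\delta$ of $y_\pm$, and therefore
\begin{equation}\label{weights}
\nu\gtrsim\delta^{-1}\ \text{ where }D\le\delta,\qquad\omega\gtrsim\delta^{-3}\jb{D/\delta}^{-4}.
\end{equation}
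Moreover the integrals of $\nu$, $\omega D^2$ and $k^2|a'|D^2$ over $[y_-,y_+]$ are bounded. For the second, note that it is $\lesssim\int(1+D^2/\delta^2)\,d\mu$. Hence $N(g)\lesssim1$.

Let $v=G_{\e_0}g$. Since $\cD(v,g)=0$ and $\e_0=c_0\delta$,
\begin{equation}\label{test}
\|g\|^2=q(v,g)-i\e_0\cB(v,g)=q(v,g)+O(\delta N(v)).
\end{equation}
Let $q^\flat$ be the form $q$ with $A=J=1$ and $\beta=0$. By the choice of $k$,
$$
q^\flat(v,g)=\int_0^\pi\big[v\phi'\big]_{y_-}^{y_+}\sin(jt)\,dt.
$$
The trace inequality on intervals of length $\delta$, with \eqref{weights}, gives $\|v(\cdot,y_\pm)\|\lesssim\delta N(v)$. So $|q^\flat(v,g)|\lesssim\delta N(v)$.

In $q-q^\flat$, integrate by parts in $t$ the terms containing $v_t$. We have $|A-1|+|A_t|+|J-1|\lesssim a$ by \eqref{glaeser}, and $|\beta|+|\beta_t|\lesssim|a'|$. Thus
$$
|q(v,g)-q^\flat(v,g)|\lesssim\int_{\{y_-<y<y_+\}}(k^2aD+k|a'|)|v|+(k|a'|D+a)|v_y|.
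$$
Since $kw_0\le1$, the first bracket is $O(\delta^{-1}\jb{D/\delta}^{-3})$ and the second is $O(\delta)$. By \eqref{weights} and the Cauchy--Schwarz inequality, the integral is $O(\delta N(v))$.

Now \eqref{test} and \eqref{energy} give $1\lesssim\delta N(v)\lesssim(\delta|F_{\e_0}(g)|)^{1/2}$, as required. \qed

\subsection{Lower bounds in Theorems \ref{logthm} and \ref{finite}}
Take $\delta$ as at the end of Section \ref{s:channel}. If $a=(|y|-b)_+^s$, then $y_+-b\approx\delta$. So $a'=0$ at points of $[y_-,y_+]$ with $D\ge C\delta$, and \eqref{hyp2} holds. If $a=\exp(-(|y|-b)_+^{-\alpha})$, the second inequality in \eqref{logder} gives $|a'|\le w_0e^{-cD/\delta}$ on $[y_-,y_+]$, and \eqref{hyp2} holds again.

In both cases $k^2-\pi^2/(y_+-y_-)^2$ is a continuous function of $k$ equal to $k^2+O(1)$. For every large integer $j$ it takes the value $j^2$ at some $k_j=j+O(1/j)$. Part 2 of Theorem \ref{main} applies at these frequencies. \qed

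\appendix
\section{Commutators and nonnegative functions}\label{app}
The forms in this paper are all of the type
\begin{equation}\label{formtype}
\cA(v,w)=\int c_1v_tw_t+c_2\cdot(v_t\nabla w+w_t\nabla v)+c_3\nabla v\cdot\nabla w+c_4(vw)_t+c_5\cdot\nabla(vw)+c_6vw,
\end{equation}
where $c_2,c_5$ are vectors and $c_3$ is a symmetric matrix. The coefficients may be complex. Those of $q$, $\cD$ and $\cB$ contain at most two derivatives of $a_\pm$, so they are $C^1$.

\begin{lemma}\label{formula}
Let $Z\in C_c^\infty(Y)$ be a real vector field. Put $\gamma=\frac12\dv Z$, $S=(\p_jZ_i)_{i,j}$ and $\cX=Z\cdot\nabla+\gamma$. Let $\cA$ be as in \eqref{formtype}, with coefficients in $C^1(\overline\cC)$. Then $\cA'$ is of the same type, with coefficients
\begin{align*}
c_1'&=-Z\cdot\nabla c_1,&c_4'&=-Z\cdot\nabla c_4+c_2\cdot\nabla\gamma,\\
c_2'&=-Z\cdot\nabla c_2+Sc_2,&c_5'&=-Z\cdot\nabla c_5+Sc_5+c_3\nabla\gamma,\\
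c_3'&=-Z\cdot\nabla c_3+Sc_3+c_3S^T,&c_6'&=-Z\cdot\nabla c_6+2c_5\cdot\nabla\gamma.
\end{align*}
If $v,w\in\cH$ and $g,h\in L^2$ satisfy $\cA(v,\cdot)=\int g\,(\cdot)$ and $\cA(w,\cdot)=\int h\,(\cdot)$ on $\cH$, then
\begin{equation}\label{virial}
\cA'(v,w)=\int g\,\cX w+h\,\cX v.
\end{equation}
\end{lemma}

\begin{proof}
For smooth $v,w$ the formulas follow by integration by parts from
$$
\nabla\cX v=\cX\nabla v+S^T\nabla v+v\nabla\gamma,\qquad(\cX v)w+v\,\cX w=\dv(Zvw).
$$
Let $\Phi_\tau$ be the flow of $Z$ and $U_\tau v=(\det D\Phi_\tau)^{1/2}\,v\circ\Phi_\tau$. This group is unitary on $L^2$, has generator $\cX$, and is strongly continuous on $\cH$. After a change of variables, $\cA(U_\tau v,U_\tau w)$ is a form of type \eqref{formtype} whose coefficients are $C^1$ in $\tau$. Therefore
$$
\cA(U_\tau v,U_\tau w)=\cA(v,w)+\tau\cA'(v,w)+o(\tau)\|v\|_{H^1}\|w\|_{H^1},
$$
uniformly in $v,w\in\cH$. Replace $w$ by $U_{-\tau}w$ and use the two equations, together with $\int hv=\cA(v,w)=\int gw$. This gives
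$$
\int h\,(U_\tau v-v)-\int g\,(U_{-\tau}w-w)=\tau\cA'(v,U_{-\tau}w)+o(\tau).
$$
Divide by $\tau$ and let $\tau\to0$.
\end{proof}

The following inequalities are classical. The first is due to Glaeser \cite{Gla63}.

\begin{lemma}
\begin{enumerate}
\item If $h\ge0$ is $C^{1,1}$ on an open set, then on each compact subset
\begin{equation}\label{glaeser}
|\nabla h|^2\le Ch.
\end{equation}
\item If $h\ge0$ is nondecreasing and $C^{s-1}$ on $[\tau-\delta,\tau]$, with $s>2$, then
\begin{equation}\label{markov}
h'(\tau)\le C\delta^{-1}\big(h(\tau)+\delta^{s-1}\big),
\end{equation}
where $C$ depends only on $s$ and the $C^{s-1}$ norm of $h$.
\end{enumerate}
\end{lemma}

\begin{proof}
For part 1, Taylor's formula gives $0\le h(y-\lambda\nabla h(y))\le h(y)-\frac\lambda2|\nabla h(y)|^2$ for a small $\lambda>0$ which is uniform on compact sets.

For part 2, the Taylor polynomial of $h$ at $\tau$ is bounded by $h(\tau)+C\delta^{s-1}$ on $[\tau-\delta,\tau]$. Markov's inequality for polynomials of fixed degree then bounds its derivative at $\tau$.
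\end{proof}

\end{document}
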